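# A Liouville theorem for all exponents for the fractional and polyharmonic Lane–Emden problems in a half-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $s\in(0,1)$ or $s\in\mathbb N$, let $N>2s$, and let $p>1$ be arbitrary. We prove that the Dirichlet problem for $(-\Delta)^su=u^p$ in a half-space of $\mathbb R^N$ has no positive solution that is monotone in the normal direction, or bounded on finite strips, or stable outside a compact set. For $s\ne1$ this is new even for bounded solutions.

## 1. Introduction

Let $N\ge2$, $N>2s$, and $H=\{x=(x',t)\in\mathbb R^{N-1}\times\mathbb R:t>0\}$. Put $\Sigma_L=\{0<t<L\}$. We study
$$(-\Delta)^su=u^p,\qquad u\ge0\quad\text{in }H,\tag{1}$$
with Dirichlet conditions. A *solution* means the following.

- If $0<s<1$: $u\in C(\mathbb R^N)$, $u=0$ outside $H$, $\int u(1+|x|)^{-N-2s}dx<\infty$, and (1) holds in distributions.
- If $s=m\in\mathbb N$: $u\in C^{2m}(\overline H)$ satisfies (1), and $u=\partial_tu=\dots=\partial_t^{m-1}u=0$ on $\partial H$.

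A solution is *stable outside a compact set* if, for some $R_0$,
$$p\int u^{p-1}\xi^2\le\mathcal E(\xi):=\|(-\Delta)^{s/2}\xi\|_{L^2(\mathbb R^N)}^2\qquad\text{for all }\xi\in C_c^\infty(H\setminus\overline{B_{R_0}}).$$

### Previous results

**The Laplacian.** For every $p>1$, positive solutions were excluded by Chen, Lin and Zou [CLZ] if they are bounded, by Dupaigne, Sirakov and Souplet [DSS] if they are monotone or bounded on strips, and by Dupaigne, Farina and Petitt [DFP] if they are stable outside a compact set. Li and Souplet [LS] and Cheng, Huang and Zou [CHZ] recently extended the last two results to second-order systems.

**The fractional Laplacian.** Nonexistence is known for $p\le\frac{N+2s}{N-2s}$ [CFY, CLL]. For bounded solutions, Fall and Weth [FW] and Quaas and Xia [QX] reached $p<\frac{N-1+2s}{(N-1-2s)_+}$. Bounded solutions are monotone [FW, BDGQ], and so are solutions bounded on strips [CGW]. A bounded solution therefore tends to a stable solution in $\mathbb R^{N-1}$, to which the classification in [DDW] applies. That argument stops at a Joseph–Lundgren exponent, which is finite in high dimensions.

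**Polyharmonic operators.** Reichel and Weth [RW] excluded bounded solutions for $p\le\frac{N+2m}{N-2m}$; see also [FC]. For $m=2$ there are results under stability assumptions, again involving a Joseph–Lundgren exponent [SZ].

To my knowledge, the full range $p>1$ in all dimensions was open for every $s\ne1$, even for bounded solutions.

### New results

**Theorem 1.** *Let $s\in(0,1)\cup\mathbb N$, $N\ge2$, $N>2s$ and $p>1$. A solution $u$ of (1) vanishes identically if one of the following holds:*

*(a) $u$ is nondecreasing in $t$;*

*(b) $u$ is bounded on every strip $\Sigma_L$;*

*(c) $u$ is stable outside a compact set.*

**Theorem 2.** *Let $0<s<1$ and $N\ge2$. Let $f\in C^1(\mathbb R)$, with $f(0)=0$ and $f(r)/r$ nondecreasing on $(0,\infty)$. Then every bounded nonnegative classical solution of $(-\Delta)^su=f(u)$ in $H$, $u=0$ outside $H$, is zero.*

Theorem 2 covers every convex $f\in C^1$ with $f(0)=0$, including sign-changing ones such as $r^p-r$. We do not settle (1) in the absence of (a)–(c). That problem is open even for $s=1$.

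### Method and credit

The starting point is the idea of Barrios, Del Pezzo, García-Melián and Quaas [BDGQ]: apply a Green inequality to a *truncated difference supported in a strip*. We use it three times. In Section 3 we truncate the difference between $u/U$ and a barrier, where $U=\lim_{t\to\infty}u$. In Sections 5 and 6 we truncate the difference between $u$ and its reflection, and estimate it in $L^\infty$ and in a weighted $L^2$ space.

For $s=1$, a truncated comparison with $U$, a Schur test and exponential weights also appear in [LS]. That proof uses Kato's inequality and the splitting $\Delta=\Delta_{x'}+\partial_t^2$. Our substitute, Proposition 5, needs only symmetry and doubling of a positive kernel.

The reflection inequalities for the Green function go back to [BGW, RW, FW]. Raising the height of a strip finitely many times to beat polynomial growth is an idea from [CHZ]. Lemma 9 is in the spirit of [W].

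**Notation.** We write $x=(x',t)$, $y=(y',\tau)$, $d=N-1$, $B_r^+(x)=B_r(x)\cap H$, and
$$\alpha=\frac{2s}{p-1},\qquad g=u^p,\qquad d\mu=u^{p+1}dx.$$
Functions on $H$ are extended by zero. Problem (1) is invariant under $u\mapsto r^\alpha u(r\,\cdot)$.

## 2. The integral equation

For a suitable $\kappa=\kappa(N,s)>0$, put
$$\Phi(a,b)=\kappa\int_0^b\frac{\sigma^{s-1}\,d\sigma}{(a+\sigma)^{N/2}},\qquad G(x,y)=\Phi(|x-y|^2,4t\tau),\qquad G[\nu](x)=\int_HG(x,y)\nu(y)\,dy.$$
By the formulas of Boggio and Riesz (see [GGS, Bu]), the Dirichlet Green function of the ball $\Omega_R=B_R(Re_N)$ is
$$G_R(x,y)=\Phi\big(|x-y|^2,\,(2t-|x|^2/R)(2\tau-|y|^2/R)\big).$$
Thus $G_R\uparrow G$ as $R\to\infty$. The following facts are immediate from the definition of $\Phi$.

- **(K1)** $\Phi$ decreases in $a$ and increases in $b$. For $\theta\ge1$, $\Phi(a/\theta,\theta b)\le\theta^N\Phi(a,b)$.
- **(K2)** $\Phi(a,b)\le Cb^sa^{-N/2}$. The reverse inequality, with another constant, holds when $b/a$ is bounded.
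- **(K3)** As $h\uparrow\infty$, $G(x+he_N,y+he_N)$ increases to $K_s(x-y)=c|x-y|^{2s-N}$.
- **(K4)** For $x,y\in\Sigma_L$ we have $G(x,y)\le\Gamma_L(x-y)$, where $\Gamma_L(z)=C_L\min(|z|^{2s-N},|z|^{-N})\mathbf 1_{\{|z_N|<L\}}$ belongs to $L^1(\mathbb R^N)$.

**Lemma 3.** *Every solution of (1) satisfies $u=G[u^p]$ in $H$.*

*Proof for $0<s<1$.* The Green–Poisson formula in $\Omega_R$ (see [Bu]) reads
$$u(x)=G_R[g](x)+c\Big(t-\frac{|x|^2}{2R}\Big)^sI_R(x),\qquad I_R(x)=\int_{H\setminus\Omega_R}\Big(\frac{|y|^2}{2R}-\tau\Big)^{-s}\frac{u(y)\,dy}{|x-y|^N}.$$
Since $G_R[g]\uparrow G[g]\le u$, the integral $I_R(x)$ has a finite limit $I(x)$.

Fix $M$ and let $R\ge2M$. On $\{|y|\le M\}\cap H$, the function $|y|^2/2R-\tau$ is at most $M^2/2R$, and its $\tau$-derivative is at most $-1/2$. So this region contributes $O(R^{s-1})$ to $I_R(x)$. On $\{|y|>M\}$, for fixed $x,\tilde x$, the ratio $|x-y|/|\tilde x-y|$ tends to $1$ uniformly as $M\to\infty$.

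Hence $I$ is constant, and $u=G[g]+c't^s$ with $c'\ge0$. By (K2), $G[\tau^{sp}]=\infty$. Therefore $c'=0$.

*Proof for $s=m$.* Let $k=2mp/(p-1)$, so that $k-2m=k/p$. Take $\eta\in C_c^\infty(B_2)$ with $0\le\eta\le1$ and $\eta=1$ on $B_1$. Given $A>0$, choose $\omega\in C^\infty([0,\infty))$, positive on $(0,\infty)$, with
$$\omega(\sigma)=\sigma^m-(-1)^mA\sigma^{2m}\ \text{ near }0,\qquad\omega(\sigma)=\sigma^m\ \text{ for }\sigma\ge1.$$
Put $\varphi=\eta^{k+m}\omega(t/\eta)$, with $\varphi=0$ where $\eta=0$. Then $\varphi\in C^{2m}(\overline H)$ satisfies the Dirichlet conditions, and $\varphi\ge ct^m\eta^k$.

Where $t/\eta$ is small, $\varphi=t^m\eta^k-(-1)^mAt^{2m}\eta^{k-m}$. Leibniz' rule gives
$$(-\Delta)^m\varphi\le\eta^{k-m}\big(C-(2m)!\,A+C_A\,t/\eta\big)$$
there, with $C$ independent of $A$. Fix $A$ large and then $\delta$ small, so that $(-\Delta)^m\varphi\le-\eta^{k-m}$ for $t\le\delta\eta$. For $t\ge\delta\eta$ we have $|\Delta^m\varphi|+\eta^{k-m}\le Ct^m\eta^{k-2m}$. Testing (1) with $\varphi$ therefore yields
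$$c\int u^pt^m\eta^k+\int u\eta^{k-m}\le C\int u\,t^m\eta^{k/p}.$$
Young's inequality gives $\int_{B_1^+}u\le C$, with $C$ independent of $u$. By scaling, $\int_{B_R^+}u\le CR^{N-\alpha}$.

Now write
$$G(x,y)=\kappa(4t\tau)^m\int_0^1\sigma^{m-1}(|x-y|^2+4t\tau\sigma)^{-N/2}d\sigma.$$
This shows that $|\nabla_y^jG(x,y)|\le C_x|y|^{m-N-j}$ for large $|y|$. Green's identity with $G(x,\cdot)\eta(\cdot/R)$ gives
$$u(x)=\int G(x,y)\eta(y/R)g(y)\,dy+O\Big(R^{-m-N}\int_{B_{2R}^+}u\Big).$$
Let $R\to\infty$. ∎

In particular, a nontrivial solution is positive in $H$. Also, the symmetric measure
$$dM=G(x,y)g(x)g(y)\,dx\,dy$$
has both marginals equal to $\mu$.

For $x\in\overline H$ and $r>0$, define
$$T(x,r)=\int_H\Phi\big(|x-y|^2+r^2,\,4(t+r)\tau\big)g(y)\,dy,\qquad W(z)=\Big(\frac{z_N}{t+r}\Big)^s.$$

**Lemma 4.** *With $C=C(N,s,p)$,*
$$r^{2s-N}\int_{B_{2r}^+(x)}Wg\le CT(x,r),\qquad T(x,r)\le Cr^{-\alpha}.\tag{2}$$
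*Moreover, for $z\in B_{2r}^+(x)$ and $0<\gamma\le1$,*
$$\int_{|y-z|\ge\gamma r}G(z,y)g(y)\,dy\le C\gamma^{-2N}W(z)T(x,r).\tag{3}$$

*Proof.* By scaling, take $r=1$. For $y\in B_2^+(x)$, the kernel defining $T$ is at least $\Phi(5,4\tau/(t+1))\ge cW(y)$. This gives the first bound in (2). By (K1), $u\ge cT$ on $B_{1/4}(x+e_N)$. So $T$ is finite and $T\ge cT^p$, which gives the second bound.

If $|y-z|\ge\gamma$, then $|x-y|^2+1\le C\gamma^{-2}|z-y|^2$. For $t\ge4$ we have $W(z)\asymp1$, and (3) follows from (K1). For $t<4$ we have $(t+1)\tau\le C(|x-y|^2+1)$, and (3) follows from the two bounds in (K2). ∎

## 3. A truncation principle

**Proposition 5.** *Let $K>0$ be a radial, radially nonincreasing function on $\mathbb R^N\setminus\{0\}$ with $K(2z)\ge cK(z)$. Let $U,F:\mathbb R^d\to(0,\infty)$ be measurable, with*
$$U(x')=\int_{\mathbb R^N}K(x-y)F(y')\,dy\ \text{ a.e.},\qquad\int_{\mathbb R^d}UF\,e^{-2|x'|}dx'<\infty.$$
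*Let $w:\mathbb R^N\to[0,1]$ be measurable, nondecreasing in $t$, and zero for $t\le0$. If*
$$U(x')w(x)\le\int_{\mathbb R^N}K(x-y)F(y')w(y)\,dy\quad\text{a.e.},\tag{4}$$
*then $w\le\frac12$ a.e.*

*Proof.* **Step 1: splitting the kernel.** Let $k(z')=\int_{\mathbb R}K(z',\sigma)\,d\sigma$. This is finite for $z'\ne0$ because $U$ is finite. With $\rho=|x'-y'|$, set
$$\pi(x',y')=\frac{k(x'-y')F(y')}{U(x')},\qquad j_\rho(\sigma)=\frac{K(x'-y',\sigma)}{k(x'-y')}.$$
For a.e. $x'$, $\pi(x',\cdot)$ is a probability density. Each $j_\rho$ is an even probability density.

By monotonicity and doubling of $K$, the $j_\rho$-mass of $\{|\sigma|\le\rho\}$ is at most $C$ times that of $\{\rho\le|\sigma|\le\sqrt3\rho\}$. Hence
$$\int\min(\sigma^2,1)\,j_\rho(\sigma)\,d\sigma\ge c\min(\rho^2,1).\tag{5}$$

**Step 2: the barrier.** Fix $\varepsilon>0$ and put
$$b(t)=\tfrac12+\tfrac12\tanh\big(\varepsilon(t+1)\big),\qquad h(x')=\sup_{t\in\mathbb R}\big(w(x',t)-b(t)\big),\qquad\ell=\operatorname{ess\,sup}h.$$
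Since $w$ is monotone in $t$, the supremum may be taken over any dense set. In particular, $h$ is measurable. It suffices to prove $\ell\le0$, because $b\to\frac12$ as $\varepsilon\to0$.

Suppose $\ell>0$. Choose $t_1>0$ with $b(t_1)\ge1-\ell/2$. We have the identity
$$\tanh a-\frac{\tanh(a+\sigma)+\tanh(a-\sigma)}2=\tanh a\,\frac{\cosh2\sigma-1}{\cosh2a+\cosh2\sigma}.$$
Together with (5) and the evenness of $j_\rho$, it gives $c_0>0$ such that
$$\int b(t+\sigma)j_\rho(\sigma)\,d\sigma\le b(t)-c_0\min(\rho^2,1)\qquad(0\le t\le t_1,\ \rho>0).$$

If $h(x')>\ell/2$, only $t\in(0,t_1)$ matters in the supremum defining $h(x')$. Insert $w(y)\le h(y')+b(\tau)$ in (4). For a.e. such $x'$ we obtain
$$h(x')\le\int\pi(x',y')\big[h(y')-c_0\min(\rho^2,1)\big]dy'.\tag{6}$$

**Step 3: truncation.** Let $\delta=\min(\ell/2,c_0/4)$ and $v=(h-\ell+\delta)_+$. Then $0\le v\le\delta$ a.e., and $v>0$ on a set of positive measure. At a.e. point of that set, (6) implies
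$$0\le\int\pi(x',y')\big[v(y')-v(x')-c_0\min(\rho^2,1)\big]dy'.$$
The bracket is negative for $\rho>1$. So the inequality remains true when the integral is restricted to $\rho\le1$.

Let $\eta(x')=e^{-|x'|}$, and consider the symmetric measure
$$dJ=\mathbf 1_{\{\rho\le1\}}F(x')k(x'-y')F(y')\,dx'dy'.$$
Multiply the restricted inequality by $UFv\eta^2$ and integrate. All terms are finite by hypothesis. Symmetrizing, we get
$$\begin{aligned}c_0\iint\rho^2v(x')\eta(x')^2dJ&\le\iint\big(v(y')-v(x')\big)v(x')\eta(x')^2dJ\\&=\tfrac12\iint\Big[v(x')v(y')\big(\eta(x')-\eta(y')\big)^2-\big((v\eta)(x')-(v\eta)(y')\big)^2\Big]dJ\\&\le2\delta\iint\rho^2v(x')\eta(x')^2dJ.\end{aligned}$$
The last step uses $|\eta(x')-\eta(y')|\le2\rho\,\eta(x')$ for $\rho\le1$. Since $2\delta<c_0$, we conclude that $v=0$ a.e. This is a contradiction. ∎

**Corollary 6.** *Let $u\ge0$ be measurable on $H$ and nondecreasing in $t$. If $u=G[u^p]$ a.e. and $\sup_x\int_{B_1^+(x)}u^{p+1}<\infty$, then $u=0$ a.e.*

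*Proof.* Otherwise $u>0$ a.e. in $H$. Let $U(x')=\lim_{t\to\infty}u(x',t)$. By monotone convergence, the integrals of $U^{p+1}$ over unit balls are uniformly bounded.

Translate the equation by $ne_N$ and let $n\to\infty$. By (K3) and monotone convergence, $U=K_s*U^p$ a.e. in $\mathbb R^N$. The function $w=u/U\in[0,1]$ satisfies
$$Uw=G[u^p]\le K_s*(U^pw).$$
Proposition 5 with $F=U^p$ gives $w\le\frac12$. But $w\to1$ as $t\to\infty$. ∎

## 4. Energy bounds and proof of Theorem 1(a)

In Sections 4–6, $u$ is a positive solution, and we seek a contradiction.

**Lemma 7.** *Under (a) or (c), there are $R_1\ge1$ and $C$ such that every measurable $\varphi\ge0$ vanishing on $B_{R_1}$ satisfies*
$$p\iint\varphi(x)\varphi(y)\,dM\le\int\varphi^2d\mu+C\Big(\int_H\tau^s|y|^{-N}g\varphi\,dy\Big)^2.\tag{7}$$

*Proof under (a).* Let $\zeta(x)=\liminf_nn\big(u(x+e_N/n)-u(x)\big)$. This is finite a.e., by monotonicity. For $h>0$,
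$$\begin{aligned}u(x+he_N)-u(x)\ge{}&\int_HG(x,y)\big[g(y+he_N)-g(y)\big]dy\\&+\int_H\big[G(x+he_N,y+he_N)-G(x,y)\big]g(y)\,dy.\end{aligned}$$
Both integrands are nonnegative, and $(\partial_t+\partial_\tau)G>0$. Fatou's lemma gives $\zeta>0$ and $\zeta\ge pG[u^{p-1}\zeta]$.

Thus $a=\zeta/u$ satisfies $pG[ga]\le ua$. Integrate
$$2\varphi(x)\varphi(y)\le\varphi(x)^2\frac{a(y)}{a(x)}+\varphi(y)^2\frac{a(x)}{a(y)}$$
against $M$. This proves (7) with $C=0$.

*Proof under (c).* We may assume $R_0\ge2$. Put $R_1=4R_0$. By monotone convergence, we may take $\varphi$ bounded, with compact support in $H$. Let $S=\int\tau^s|y|^{-N}g\varphi$.

For large $R$, let $\xi=G_R[g\varphi]\ge0$. This is the weak solution of $(-\Delta)^s\xi=g\varphi$ in the $H^s(\mathbb R^N)$-closure of $C_c^\infty(\Omega_R)$. By (K2), $\xi\le CS$ on $B_{3R_0}$. Fix $\chi\in C_c^\infty(B_{2R_0})$ equal to $1$ near $\overline{B_{R_0}}$. We claim that
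$$\mathcal E(\chi\xi)\le CS^2,\quad\text{with $C$ independent of $R$ and $\varphi$.}$$

For $s=m$, the source vanishes on $B_{4R_0}$. So Caccioppoli's inequality gives $\|\xi\|_{H^m(B_{2R_0})}\le C\|\xi\|_{L^2(B_{3R_0})}$. Its proof only tests with $\xi$ times cutoff functions, so the constant does not depend on $R$.

For $s<1$, we have $\mathcal E(\xi,\chi^2\xi)=0$, and hence
$$\mathcal E(\chi\xi)=c\iint\frac{\xi(x)\xi(y)(\chi(x)-\chi(y))^2}{|x-y|^{N+2s}}\,dx\,dy\le CS^2+CS\int_{|y|\ge3R_0}\frac{\xi(y)\,dy}{|y|^{N+2s}}.$$
The last integral is at most $C\xi(e_N)\le CS$, by the Poisson formula in $B_{1/2}(e_N)$. This proves the claim.

Let $X=\mathcal E(\xi)=\int\xi g\varphi$ and $Y=\frac1p\int\varphi^2d\mu$. Since $\mathcal E(\xi,\chi\xi)=0$, we have $\mathcal E((1-\chi)\xi)\le X+CS^2$. By density, $(1-\chi)\xi$ is admissible in the stability inequality. Cauchy–Schwarz gives
$$X^2\le\int\varphi^2d\mu\int u^{p-1}(1-\chi)^2\xi^2\le Y(X+CS^2).$$
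Hence $X\le Y+CS^2$. Let $R\to\infty$. ∎

**Lemma 8.** *If (7) holds, then for $0<r\le1$ and $x\in\overline H$ with $|x|\ge R_1+3$,*
$$\mu(B_r^+(x))\le Cr^{N-2s}T(x,r)^2.\tag{8}$$
*Consequently $\sup_x\mu(B_1^+(x))<\infty$.*

*Proof.* Put $E(a)=\mu(B_{ar}^+(x))$ and $Q=r^{N-2s}T(x,r)^2$. Let $1\le a<b\le2$ and $\delta=(b-a)/2$. Take a cutoff $0\le\varphi\le1$ equal to $1$ on $B_{ar}(x)$, zero outside $B_{(a+\delta)r}(x)$, and with Lipschitz constant $1/(\delta r)$. By (7),
$$\Big(1-\frac1p\Big)\int\varphi^2d\mu\le\frac12\iint\big(\varphi(z)-\varphi(y)\big)^2dM+C\Big(\int\tau^s|y|^{-N}g\varphi\Big)^2.$$
On $B_{2r}^+(x)$ we have $\tau^s|y|^{-N}\le CW(y)$. By (2) and $r\le1$, the last term is at most $CQ$.

Let $0<\gamma<1$. Pairs with $|z-y|<\gamma\delta r$ contribute at most $\gamma^2E(b)$ to the double integral. By (3) and (2), the other pairs contribute at most $C(\gamma\delta)^{-2N}Q$. Fixing $\gamma$ small gives
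$$E(a)\le2^{-2N-1}E(b)+C(b-a)^{-2N}Q.$$
Iterate along $a_j=2-2^{-j}$. Since $E(2)<\infty$, we obtain $E(1)\le CQ$. The last assertion follows from (2) and the local boundedness of $u$ on $\overline H$. ∎

Lemmas 7 and 8, together with Corollary 6, prove **Theorem 1(a)**.

## 5. Proof of Theorem 1(b)

### Reflection inequalities

This subsection does not use (b). Let $x^\lambda=(x',2\lambda-t)$, $u^\lambda(x)=u(x^\lambda)$ and $g^\lambda=(u^\lambda)^p$. For distinct $x,y\in\Sigma_\lambda$, set
$$A(x,y)=G(x^\lambda,y^\lambda)-G(x,y^\lambda),\qquad D(x,y)=G(x,y)-G(x^\lambda,y).$$
By (K1), $A>0$. With $\bar t=2\lambda-t$ and $\bar\tau=2\lambda-\tau$,
$$\frac{A-D}\kappa=\int_{4t\tau}^{4\bar t\bar\tau}\frac{\sigma^{s-1}d\sigma}{(|x-y|^2+\sigma)^{N/2}}-\int_{4\bar t\tau}^{4t\bar\tau}\frac{\sigma^{s-1}d\sigma}{(|x-y^\lambda|^2+\sigma)^{N/2}}>0.$$
Indeed, both endpoints of the second integral lie between those of the first, and $|x-y^\lambda|>|x-y|$.

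Also $G(x^\lambda,y)\ge G(x,y)$ when $\tau\ge2\lambda$. Hence
$$u^\lambda(x)-u(x)\ge\int_{\Sigma_\lambda}\big(Ag^\lambda-Dg\big)\,dy\qquad(x\in\Sigma_\lambda).\tag{9}$$
Since $A\ge D_+$, the truncation $v_\lambda=(u-u^\lambda)_+\mathbf 1_{\Sigma_\lambda}$ satisfies
$$v_\lambda(x)\le\int_{\Sigma_\lambda}D_+(x,y)\,(g-g^\lambda)_+(y)\,dy.\tag{10}$$

Finally, there is $C_0=C_0(N,s)$ such that
$$D_+(x,y)\le G(x,y)\,\mathbf 1_{\{|x'-y'|\le C_0\lambda\}}.\tag{11}$$
To see this, note that $|\Phi_a|\le N\Phi/(2a)$, and that $b\Phi_b\ge s2^{-N/2}\Phi$ when $b\le a$. So for $0<t<2\lambda$, $0<\tau<\lambda$, $|x'-y'|>C_0\lambda$ and $C_0$ large,
$$\partial_t\log G\ge\frac{s2^{-N/2}}{2\lambda}-\frac{2N}{C_0^2\lambda}>0.$$
Thus $D<0$ when $|x'-y'|>C_0\lambda$.

### Moving the plane

Assume (b). For $\lambda\le L$, (10), (11) and (K4) give $\|v_\lambda\|_\infty\le\omega_L(\lambda)\|v_\lambda\|_\infty$, where
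$$\omega_L(\lambda)=p\sup_{x\in\Sigma_\lambda}\int_{\{v_\lambda>0\}}\Gamma_L(x-y)u(y)^{p-1}dy.$$
Since $\omega_1(\lambda)\to0$ as $\lambda\to0$, we have $v_\lambda=0$ for small $\lambda$. Let
$$\lambda_*=\sup\{\lambda:v_{\lambda'}=0\text{ for all }\lambda'\le\lambda\}.$$
Suppose $\lambda_*<\infty$, and put $L=\lambda_*+1$. By continuity, $v_{\lambda_*}=0$. We show that $\omega_L(\lambda)\to0$ as $\lambda\downarrow\lambda_*$, which contradicts the definition of $\lambda_*$.

Take $\lambda_n\downarrow\lambda_*$ and $x_n\in\Sigma_{\lambda_n}$, and let $u_n=u(\cdot+(x_n',0))$. These functions are equicontinuous on compact subsets of $H$. Indeed, let $x,\tilde x$ lie in such a set, with $|x-\tilde x|\le r^2$ and $r$ small. Split $G[u_n^p](\tilde x)$ at $|y-x|=r$. Using (K3) and (b) on the inner part and (K1) on the outer part gives
$$u_n(\tilde x)\le Cr^{2s}+(1+Cr)u_n(x).$$
So a subsequence converges locally uniformly in $H$ to some $\bar u$. By (9) at $\lambda_*$ and Fatou's lemma,
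$$\bar u^{\lambda_*}(x)-\bar u(x)\ge\int_{\Sigma_{\lambda_*}}(A-D)\,\bar u^p\,dy.$$
Hence either $\bar u\equiv0$ in $\Sigma_{\lambda_*}$, or $\bar u^{\lambda_*}>\bar u$ throughout $\Sigma_{\lambda_*}$. In both cases the uniformly bounded functions
$$q_n=u_n^{p-1}\mathbf 1_{\Sigma_{\lambda_n}\cap\{u_n>u_n^{\lambda_n}\}}$$
tend to $0$ a.e. The functions $\Gamma_L((0,t_n)-\cdot)$ form a precompact family in $L^1$. Therefore $\int\Gamma_L((0,t_n)-y)q_n(y)\,dy\to0$, as required.

Thus $\lambda_*=\infty$, and $u$ is nondecreasing in $t$. Part (a) now proves **Theorem 1(b)**. ∎

## 6. Proof of Theorem 1(c)

Assume (c), so that (7) and (8) hold. We prove that $u$ is bounded on every strip.

**Lemma 9.** *There are $\varepsilon_0,C>0$ such that, if $x\in H$, $|x|\ge R_1+3$ and $T(x,1)\le\varepsilon_0$, then $u(x)\le CT(x,1)$.*

*Proof.* Let $\theta(r)=r^\alpha T(x,r)$ and $q=2p/(p+1)>1$. By (8) and Hölder's inequality,
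$$r^{2s-N}\int_{B_r^+(x)}g\le Cr^{-\alpha}\theta(r)^q\qquad(r\le1).\tag{12}$$
For $0<\gamma<1$, split the integral defining $T(x,\gamma r)$ at $|y-x|=r$. By (K1), the bound $\Phi(a,b)\le Ca^{s-N/2}$, and (12),
$$\theta(\gamma r)\le2^N\gamma^\alpha\theta(r)+C_\gamma\theta(r)^q.$$
Fix $\beta\in(\alpha/q,\alpha)$. Choose $\gamma$ with $2^N\gamma^\alpha\le\gamma^\beta/2$, and then $\varepsilon_0\le1$ with $C_\gamma\varepsilon_0^{q-1}\le\gamma^\beta/2$. By induction, $\theta(\gamma^j)\le\gamma^{j\beta}\theta(1)$.

Decompose $u(x)=G[g](x)$ over the annuli with radii $\gamma^j$. By (3), (K3) and (12),
$$u(x)\le C\theta(1)+C\sum_{j\ge0}\gamma^{j(\beta q-\alpha)}\theta(1)^q\le C\theta(1).\qquad∎$$

Define
$$\psi_\lambda=(1-g^\lambda/g)_+\mathbf 1_{\Sigma_\lambda}\in[0,1],$$
$$Z(h,\delta)=\{k\in\mathbb Z^d:\ u>\delta\text{ somewhere in }(k+[0,1]^d)\times(0,h)\}.$$
The next lemma says that, near each distant cell of $Z(h,\delta)$, monotonicity fails by a definite amount.

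**Lemma 10.** *For all $h,\delta>0$ there is $\Lambda\ge1$ such that every $k\in Z(h,\delta)$ with $|k|\ge\Lambda$ satisfies*
$$\int_0^\Lambda\int_{\{|x'-k|<\Lambda\}}\psi_\lambda^3\,d\mu\,d\lambda\ge\frac1\Lambda.$$

*Proof.* Otherwise, choose $k_n$ violating the assertion with $\Lambda=n$. Put $u_n=u(\cdot+(k_n,0))$, and let $T_n$ be the corresponding function $T$. By Lemma 9 and (K1), $T_n(0,1)\ge c>0$ for large $n$. By Lemma 8, the $u_n$ are uniformly bounded in $L^{p+1}$ on unit balls.

By (2), (3) and (K1), for $R\ge1$ and $z\in B_R^+$,
$$\int_{|y|\ge2R}G(z,y)u_n^p\,dy\le CR^{-\alpha},\qquad T_n(0,1)\le C\int_{B_R^+}u_n^p+CR^{-\alpha}.\tag{13}$$
On bounded sets, $G$ is a weakly singular kernel, so it defines a compact operator on $L^{(p+1)/p}$. With (13), this shows that a subsequence of $u_n=G[u_n^p]$ converges in $L^1_{\rm loc}(\overline H)$ and a.e. to some $\bar u$. By uniform integrability, $u_n^p\to\bar u^p$ in $L^1_{\rm loc}(\overline H)$.

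Now (13) gives $\bar u=G[\bar u^p]$ a.e. and $\bar u\not\equiv0$. The uniform local $L^{p+1}$ bound passes to $\bar u$.

By the choice of $k_n$ and Fatou's lemma, $\bar u(x)\le\bar u(x^\lambda)$ for a.e. $(x,\lambda)$ with $0<t<\lambda$. So $\bar u$ has a representative that is nondecreasing in $t$. This contradicts Corollary 6. ∎

For $0<\varepsilon\le1$, put
$$\eta(x)=e^{-\varepsilon|x'|},\qquad n_\varepsilon(h,\delta)=\sum_{k\in Z(h,\delta)}e^{-2\varepsilon|k|}\le C\varepsilon^{-d}.$$

**Lemma 11.** *For each $\Lambda\ge1$ there are $\delta',C>0$ such that, for all $\lambda\le\Lambda$ and $\varepsilon\le1$,*
$$\int\psi_\lambda^3\eta^2d\mu\le C+C\varepsilon^2n_\varepsilon(\Lambda,\delta').$$

*Proof.* Write $\psi=\psi_\lambda$ and $\varphi=\psi\eta$. Let $\|\cdot\|$ denote the norm of $L^2(\mu)$. By Lemma 8, $\|\varphi\|<\infty$. The binomial series gives
$$\frac{v_\lambda}u=1-(1-\psi)^{1/p}\ge\frac\psi p+c_p\psi^2,\qquad c_p=\frac{p-1}{2p^2}.\tag{14}$$
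Since $0\le\varphi\le1$, inequality (7) implies
$$p\iint\varphi(x)\varphi(y)\,dM\le\|\varphi\|^2+C.$$
Indeed, pairs with a point in $B_{R_1}$ have $M$-measure at most $2\mu(B_{R_1}^+)$, and $\int_{|y|\ge R_1}\tau^s|y|^{-N}g\le CT(0,1)$.

Multiply (10) by $g\psi\eta^2$, integrate, and use (11) and (14). Then symmetrize, noting that
$$\eta(x)^2+\eta(y)^2\le2\cosh(C_0\Lambda\varepsilon)\,\eta(x)\eta(y)\qquad\text{if }|x'-y'|\le C_0\Lambda.$$
The result is
$$\frac1p\|\varphi\|^2+c_p\int\psi^3\eta^2d\mu\le\frac{\cosh(C_0\Lambda\varepsilon)}p\big(\|\varphi\|^2+C\big).$$
Therefore
$$\int\psi^3\eta^2d\mu\le C+C\varepsilon^2\|\varphi\|^2.\tag{15}$$

It remains to bound $\|\varphi\|$. Let $Pf=G[gf]/u$. Since $P1=1$ and $M$ is symmetric, $P$ is a contraction on $L^2(\mu)$. By (10), (11) and (14),
$$\varphi\le C_1P\varphi,\qquad C_1=pe^{C_0\Lambda}.$$
Let $S=\Sigma_\Lambda\cap\{u\le\delta'\}$. For $f_1,f_2\ge0$ supported in $S$, (K4) gives
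$$\int f_1\,Pf_2\,d\mu\le\|\Gamma_\Lambda\|_{L^1}\|gf_1\|_{L^2(dx)}\|gf_2\|_{L^2(dx)}\le(\delta')^{p-1}\|\Gamma_\Lambda\|_{L^1}\|f_1\|\,\|f_2\|.$$
Choose $\delta'$ with $C_1(\delta')^{p-1}\|\Gamma_\Lambda\|_{L^1}\le\frac12$. Then
$$\|\varphi\mathbf 1_S\|\le\tfrac12\|\varphi\mathbf 1_S\|+C_1\|\varphi\mathbf 1_{S^c}\|.$$
Using Lemma 8 on each cell, we conclude that
$$\|\varphi\|^2\le C\int_{\Sigma_\Lambda\cap\{u>\delta'\}}\eta^2d\mu\le Cn_\varepsilon(\Lambda,\delta').$$
Insert this in (15). ∎

**End of the proof.** Multiply the inequality of Lemma 10 by $e^{-2\varepsilon|k|}$ and sum over $k$. The sets $\{|x'-k|<\Lambda\}$ have bounded overlap, and only finitely many $k$ have $|k|<\Lambda$. By Lemma 11, for every $(h,\delta)$ there are $(\Lambda,\delta')$ and $C$, all independent of $\varepsilon$, such that
$$n_\varepsilon(h,\delta)\le C+C\varepsilon^2n_\varepsilon(\Lambda,\delta').$$
Apply this $j\ge d/2$ times, and then use $n_\varepsilon\le C\varepsilon^{-d}$. We find that $n_\varepsilon(h,1)$ stays bounded as $\varepsilon\to0$.

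So $Z(h,1)$ is finite for every $h$. Since $u$ is continuous on $\overline H$, it is bounded on every strip. Part (b) now proves **Theorem 1(c)**. ∎

## 7. Proof of Theorem 2

We use [BDGQ, Theorem 1]: if $0<s<1$, $N\ge2$ and $f\in C^1(\mathbb R)$, every bounded, nonnegative, nontrivial classical solution is positive in $H$ and increasing in $t$.

Suppose $u$ is such a solution, and let $U=\lim_{t\to\infty}u$. Choose $\Lambda>\max(0,-f'(0))$ and put $f_\Lambda(r)=f(r)+\Lambda r$. Then $f_\Lambda(r)/r$ is positive and nondecreasing for $r>0$.

Let $K=\int_0^\infty e^{-\Lambda\sigma}p_\sigma\,d\sigma$ be the kernel of $((-\Delta)^s+\Lambda)^{-1}$. The fractional heat kernel $p_\sigma$ is radially decreasing, and $p_\sigma(z)\asymp\sigma(\sigma^{1/(2s)}+|z|)^{-N-2s}$ [BG]. So $K$ satisfies the hypotheses of Proposition 5.

Translating upward and passing to the limit gives $((-\Delta)^s+\Lambda)U=f_\Lambda(U)$ in distributions on $\mathbb R^N$. Since $U$ is bounded, $U=K*f_\Lambda(U)$.

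The function $z=u-K*f_\Lambda(u)$ is bounded, continuous, and nonpositive outside $H$. It solves $((-\Delta)^s+\Lambda)z=0$ in $H$, classically by interior regularity. A positive maximum of $z-\varepsilon(1+|x|^2)^{s/2}$ must lie in $H$, and there the equation gives $\Lambda z\le C\varepsilon$. Letting $\varepsilon\to0$ shows that $z\le0$.

With $w=u/U$, we therefore have
$$Uw\le K*f_\Lambda(u)\le K*\big(f_\Lambda(U)\,w\big).$$
Proposition 5 with $F=f_\Lambda(U)$ gives $w\le\frac12$. This contradicts $w\to1$ as $t\to\infty$. ∎
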